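\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}

\title{Dimension-free KAM estimates and\\ the sharp threshold in Kolmogorov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An analytic perturbation of size $\ve$ of a non-degenerate integrable Hamiltonian leaves invariant tori everywhere outside a set of measure $O(\sqrt\ve)$. For general perturbations, the explicit forms of this statement require $\ve$ to be smaller than a power of $1/d!$, where $d$ is the number of degrees of freedom. We determine the true dependence on $d$. We first prove a KAM theorem in which no constant depends on $d$. Its only smallness parameter is a weighted $\ell^q$ quasi-norm of the Fourier coefficients of the perturbation. It holds for every $q<1/2$ and fails for $q=1/2$. We deduce that Chirikov's resonance overlap criterion is correct up to logarithmic factors for trigonometric potentials of bounded degree, uniformly in $d$. For perturbations bounded on a complex strip of width $s$, we show that the threshold equals $\big(\sum_{n\in\Z}\cosh(2sn)^{-1/3}\big)^{-3d/2}$ up to powers of $d$. Below it the tori fill most of the phase space. Above it the relative measure of all invariant Lagrangian graphs can tend to zero.
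\end{abstract}

\section{Introduction}

Poincar\'e showed that a generic perturbation destroys the first integrals of an integrable system, and for a long time this was taken as evidence for ergodicity. Kolmogorov, Arnold and Moser \cite{Kol,Ar,Mo} found that most motions remain quasi-periodic if the perturbation is small enough. The relevance of their discovery to systems of many bodies depends on a quantitative question. \emph{How small must the perturbation be when the number of degrees of freedom is large?}

Let $\T^d=\R^d/2\pi\Z^d$ and consider the real-analytic Hamiltonian system
\[
H(y,x)=K(y)+P(y,x),\qquad \dot y=-H_x,\quad \dot x=H_y,\qquad \det K_{yy}\ne0 .
\]
A (primary) \emph{KAM torus} is an invariant analytic Lagrangian graph over $\T^d$ on which the flow is analytically conjugate to a Diophantine translation $x\mapsto x+\omega t$. The \emph{Kolmogorov set} $\mathscr K$ is the union of these tori.

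Neishtadt \cite{Ne} and P\"oschel \cite{P82} proved that the complement of $\mathscr K$ has measure $O(\sqrt\ve)$ when $P$ has size $\ve$. Biasco and Chierchia \cite{BC} computed the constant up to factors depending on $d$ and on the Diophantine exponent. Koudjinan's thesis \cite{Kou}, which is our starting point, made every constant explicit; see also \cite{CK}. The constants in its version of Arnold's scheme exceed $d^{2d}$. A threshold of the form $(d!)^{-\alpha}$ is the standard outcome of the theory \cite{Wa,DFP}, and we know of no better one for general perturbations. Better results are known under structural assumptions. Wayne \cite{Wa} obtained a negative power of $d$ for short range interactions. Infinitely many degrees of freedom can be handled when there is a spatial structure or a decay of the masses \cite{FSW,P90,DFP}.

Physicists use a different rule. A harmonic of amplitude $a$ creates a resonant zone of width about $\sqrt a$. Chirikov's criterion \cite{Ch,CKS} predicts that the tori disappear when these widths add up to the size of the domain. The rule mentions neither the dimension nor a Diophantine condition. In this paper we prove a KAM theorem of this form, together with converse results.

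Our scheme can be summarized as follows. We regard the frequency $\omega$ as random and reveal one binary digit of each coordinate at each step. At step $j$ we eliminate, once, the harmonics that are non-resonant at scale $2^{-j}$, and we keep all the others. We measure the perturbation by the sum of the powers $2q$ of the widths of its harmonics, in units of $2^{-j}$. Over $n$ steps the contribution of a harmonic grows by $2^{2qn}$, but the harmonic stays resonant only with probability $O(2^{-n})$. For $q<1/2$ the expected size therefore decays. Harmonics are never counted, and this is why $d$ does not appear. To pass from frequencies to phase space without losing factors of $d$, we estimate a flux through the boundary of each frequency cube.

\subsection{Main results}

\begin{itemize}
\item[(i)] Theorem \ref{thm:main} bounds the relative measure of the complement of $\mathscr K$ by
\[
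\mathrm{const}\cdot\Big(\sum_{k\in\Z^d}\big(e^{\sigma|k|_1}\sup|\hat P_k|\big)^q\Big)^{1/(2q)},\qquad q<\tfrac12,
\]
with a constant independent of $d$. We assume no convexity of $K$ and no structure of $P$. Theorem \ref{thm:end} shows that Theorem \ref{thm:main} does not extend to $q=1/2$.

\item[(ii)] Theorem \ref{thm:sup} treats the setting of \cite{BC,Kou,CK}: an arbitrary bounded domain, and $|P|\le\ve$ on a strip of width $s$. The constant in front of $\sqrt\ve$ is at most a polynomial in $d$ and $1/s$ times $\Theta(s)^{3d/4}$, where
\[
\Theta(s):=\sum_{n\in\Z}\cosh(2sn)^{-1/3}.
\]

\item[(iii)] Theorem \ref{thm:thr} shows that this rate is exact. For fixed $s$, the largest $\ve$ that guarantees that $\mathscr K$ fills half of the phase space is $d^{O(1)}\Theta(s)^{-3d/2}$. For $s=1$ this is roughly $6.98^{-d}$.

\item[(iv)] Theorem \ref{thm:chir} concerns trigonometric potentials with arbitrary prescribed bounds on their amplitudes. The largest possible measure of the complement of $\mathscr K$ agrees with Chirikov's sum, truncated at $1$, up to powers of the degree and of the logarithm of the number of harmonics.
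\end{itemize}

\subsection{Notations and set up}

We write $|\cdot|$, $|\cdot|_1$ and $|\cdot|_2$ for the sup-norm, the $1$-norm and the Euclidean norm on $\C^d$. For a matrix, $\|B\|$ is the operator norm associated with $|\cdot|$. If $B$ is symmetric, it is also the operator norm associated with $|\cdot|_1$. The complex and real open $r$-neighbourhoods in the sup-norm are $D_r(\cdot)$ and $B_r(\cdot)$, and $\T^d_s=\{|\mathrm{Im}\,x|<s\}$. Cubes are closed, with sides parallel to the axes. We write $\meas$ for outer Lebesgue measure.

For $P=\sum_k\hat P_k(y)e^{\ii k\cdot x}$ on $D_\rho(y_0)\times\T^d_s$ and $0<q\le1$, set $\av P=\hat P_0$ and
\[
\|P\|_{q;\rho,s}:=\Big(\sum_{k\in\Z^d}\Big(e^{s|k|_1}\sup_{D_\rho(y_0)}|\hat P_k|\Big)^q\Big)^{1/q}.
\]
The centre $y_0$ will be clear from the context. This quantity decreases as $q$ increases, and its $q$-th power is subadditive. For $q\le1$, sequences satisfy $\|a*b\|_{\ell^q}\le\|a\|_{\ell^q}\|b\|_{\ell^q}$.

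\emph{The letters $C$ and $c$ denote positive absolute constants. In particular they do not depend on $d$.} The constants $C_s$ and $c_s$ depend only on $s$.

\subsection{General remarks}

\begin{enumerate}
\item Several ingredients have a history. The shrinking action domains are those of Arnold's scheme \cite{Ar,Kou}. Removing the non-resonant harmonics scale by scale is the idea of renormalization \cite{ED,Koc}. Fractional moments of random denominators come from localization theory \cite{AM} and are used in a KAM-like iteration in \cite{Im}. Fourier norms adapted to the scarcity of small divisors appear in \cite{P21}. Excluding tori by showing that orbits are not minimizing is the method of converse KAM theory \cite{MMS}.
\item We have not optimized the polynomial and logarithmic factors.
\item Our converse results concern the measure of primary tori. They do not exclude secondary tori, and they do not locate the breakdown of the last torus.
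\end{enumerate}

\section{A dimension-free KAM theorem}

\subsection{Assumptions}\label{ass}

Let $y_*\in\R^d$, $r>0$, $0<\sigma\le1$ and $1/3\le q<1/2$. Let $H=K+P$ be real-analytic on $D_r(y_*)\times\T^d_\sigma$, with
\[
\sup_{D_r(y_*)}\|K_{yy}\|\le\mathsf K,\qquad \|K_{yy}(y_*)^{-1}\|\le\mathsf T,\qquad \|P\|_{q;r,\sigma}<\infty .
\]
Set $\eta:=\mathsf{TK}\ge1$ and $\theta:=1-2q$. Fix $0<R\le2^{-9}\mathsf Kr/\eta^2$, and let $\Omega$ be the cube with centre $K_y(y_*)$ and half-side $R$. Define the \emph{cell}
\[
U:=\{y\in\R^d:\ |y-y_*|\le2\mathsf TR,\ K_y(y)\in\Omega\}.
\]
We shall see that $K_y$ maps $U$ bijectively onto $\Omega$. Call a KAM torus \emph{regular} if the conjugacy to the translation can be chosen of the form $x\mapsto(v(x),x+u(x))$, holomorphic on $\T^d_{\sigma/2}$, with $|u|\le10^{-3}\sigma$.

\subsection{Statement of the KAM Theorem}

\begin{theorem}\label{thm:main}
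There is an absolute constant $C_*$ such that, under the assumptions of \S\ref{ass} and with
\[
\boxed{\ \mathfrak e:=C_*\,\frac{\eta^2}{\sigma^4\theta^6}\,\frac{\sqrt{\mathsf K\,\|P\|_{q;r,\sigma}}}{R}\ }
\]
the following hold.
\begin{itemize}
\item[(a)] The points $y\in U$ for which $H$ has no regular KAM torus of frequency $K_y(y)$ form a set of measure at most $\mathfrak e\meas U$.
\item[(b)] The points of $U\times\T^d$ that lie on no regular KAM torus form a set of measure at most $\mathfrak e\meas(U\times\T^d)$.
\end{itemize}
\end{theorem}

The range $q<1/3$ follows from the case $q=1/3$ by monotonicity.

\subsection{Some preliminary facts}

After dividing $H$ by $\mathsf K$, we may assume throughout this section that $\mathsf K=1$. Put $A:=K_{yy}(y_*)$, so that $\|A\|\le1$ and $\|A^{-1}\|\le\eta$.

\begin{lemma}[Cauchy estimates]\label{lem:cauchy}
Let $F:D_\rho(y)\to\C$ and $V:D_\rho(y)\to\C^d$ be holomorphic, with $|F|\le m$ and $|V|_1\le m$. Then at the point $y$, for every matrix $B$,
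\[
|F_y|_1\le\frac m\rho,\qquad |\tr(V_yB)|\le\frac{m\|B\|}\rho,\qquad \|F_{yy}\|\le\frac{4m}{\rho^2},\qquad |\tr(F_{yy}B)|\le\frac{4m\|B\|}{\rho^2}.
\]
\end{lemma}

\begin{proof}
Cauchy's inequality on complex lines gives $|F_y\cdot\xi|\le m|\xi|/\rho$ and $|V_y\xi|_1\le m|\xi|/\rho$. The trace of $V_yB$ is the mean of $\xi\cdot V_yB\xi$ over $\xi\in\{\pm1\}^d$. This proves the first two bounds. For the other two, take $V=F_y$ on $D_{\rho/2}(y)$.
\end{proof}

\begin{lemma}[Frequency cubes]\label{lem:cube}
Let $y_0$ be real, and let $K$ be any real-analytic function on $D_{\rho/2}(y_0)$ with $\|K_{yy}-A\|\le1/(2\eta)$. Let $Q$ be a cube of half-side $h:=\rho/(32\eta)$ whose centre is within $h$ of $K_y(y_0)$. Then $K_y$ is injective and $\|K_{yy}^{-1}\|\le2\eta$. The inverse $Y$ of $K_y$ is defined and $2\eta$-Lipschitz on $D_{8h}(K_y(y_0))$, and $Y(D_h(Q))\subset D_{\rho/4}(y_0)$. Moreover, with $J:=|\det Y_\omega|$, the following hold.
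\begin{itemize}
\item[(a)] $|\partial_{y_l}\log\det K_{yy}|\le C/\rho$ on $D_{\rho/4}(y_0)$, for every $l$.
\item[(b)] If $Q'\subset Q$ is a cube of half-side $h'$, $k\in\Z^d\setminus\{0\}$ and $t>0$, then
\[
\int_{Q'\cap\{|k\cdot\omega|\le t\}}J\le\frac{Ct}{h'}\int_{Q'}J .
\]
\item[(c)] If $V:D_h(Q)\to\C^d$ is holomorphic, $|V|_1\le m$, and $\mathbf n$ is the unit normal to $\partial Q$, then
\[
\int_{\partial Q}|V\cdot\mathbf n|\,J\le\frac{Cm}h\int_QJ .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The map $y\mapsto y-A^{-1}(K_y(y)-\omega)$ has Lipschitz constant at most $1/2$. This gives the first assertions.

The function $F(y):=\big(K_y(y)-K_y(y_0)-A(y-y_0)\big)_l$ is bounded by $\rho/\eta$, and $\partial_{y_l}\log\det K_{yy}=\tr(F_{yy}K_{yy}^{-1})$. Thus (a) follows from Lemma \ref{lem:cauchy}.

Since $Y_\omega=K_{yy}^{-1}$ is symmetric, $|\partial_{\omega_i}Y|_1\le2\eta$. By (a), $|\partial_{\omega_i}\log J|\le C/h$. Hence $J$ varies by at most a factor $C$ along any segment in $Q$ parallel to an axis. Integrating first in a variable $\omega_i$ with $k_i\ne0$ gives (b).

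At the two ends of a segment crossing $Q$ in the $i$-th direction, $|V_i|$ is at most the integral of $|V_i|/(2h)+|\partial_{\omega_i}V_i|$ over the segment. Therefore the left side of (c) is at most
\[
C\int_Q\Big(\frac{|V|_1}h+\sum_i|\partial_{\omega_i}V_i|\Big)J .
\]
Lemma \ref{lem:cauchy}, with $B$ diagonal with entries of modulus one, gives $\sum_i|\partial_{\omega_i}V_i|\le m/h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{KAM step}

\begin{lemma}[KAM step]\label{lem:step}
Let $K+P$ be real-analytic on $D_\rho(y_0)\times\T^d_s$, where $y_0$ is real and $\|K_{yy}-A\|\le1/(4\eta)$. Let $0<\delta<s\le1$ and assume
\[
\mu:=\rho^{-2}\|P\|_{q;\rho,s}\le c\,\delta/\eta
\]
with $c$ sufficiently small. Let $Q$ be the cube with centre $\omega_0:=K_y(y_0)$ and half-side $h=\rho/(32\eta)$. Let $\Pi$ be the projection onto the harmonics $k\ne0$ with $|k\cdot\omega_0|<4|k|_1\rho$. Then there is a real-analytic symplectic embedding $\phi:D_{3\rho/4}(y_0)\times\T^d_{s-\delta}\to D_\rho(y_0)\times\T^d_s$ such that
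\[
(K+P)\circ\phi=K_++\Pi P+P',\qquad K_+:=K+\av P,
\]
and the following hold.
\begin{itemize}
\item[(a)] $\|P'\|_{q;3\rho/4,s-\delta}\le C\mu^2\rho^2/\delta$.
\item[(b)] In the norm $|(y,x)|_\rho:=\max(|y|/\rho,|x|)$, we have $|\phi-\mathrm{id}|_\rho\le C\mu$, and $D\phi$ has operator norm at most $1+C\mu/\delta$.
\item[(c)] $\|\partial_y^2(K_+-K)\|\le C\mu$ on $D_{3\rho/4}(y_0)$. Lemma \ref{lem:cube} applies to $K$ and to $K_+$, and on $Q$ the corresponding objects satisfy
\[
|Y_+-Y|\le C\eta\mu\rho,\qquad |\log(J_+/J)|\le C\eta\mu .
\]
\item[(d)] For $\mathcal U:=Y(Q)\times\T^d$ and $\mathcal U_+:=Y_+(Q)\times\T^d$, we have $\meas(\mathcal U\setminus\phi(\mathcal U_+))\le C\eta\mu\meas\mathcal U$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: the transformation.} Let $P^{\rm nr}:=P-\av P-\Pi P$. Since $\|K_{yy}\|\le2$, its harmonics satisfy $|k\cdot K_y|\ge2|k|_1\rho$ on $D_\rho(y_0)$. Define
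\[
\chi:=\sum_k\frac{\hat P^{\rm nr}_k(y)}{\ii\,k\cdot K_y(y)}\,e^{\ii k\cdot x}.
\]
Both $|\chi|$ and $|\chi_x|_1$ are at most $\mu\rho/2$. So in the norm $|\cdot|_\rho$ the Hamiltonian vector field of $\chi$ is at most $C\mu$ on $D_{15\rho/16}(y_0)\times\T^d_s$. Its derivative is at most $C\mu/\delta$ on $D_{7\rho/8}(y_0)\times\T^d_{s-\delta/2}$. Its flow $\phi^t$, started in $D_{3\rho/4}(y_0)\times\T^d_{s-\delta}$, stays in the latter set for complex times $|t|\le2$. The map $\phi:=\phi^1$ satisfies (b).

\textbf{Step 2: the new perturbation.} Put $\mathcal LG:=G_x\cdot\chi_y-G_y\cdot\chi_x$. Then $\mathcal LK=-P^{\rm nr}$, and the Lie series gives the stated decomposition with
\[
P'=\sum_{n\ge1}\Big(\frac{\mathcal L^nP}{n!}-\frac{\mathcal L^nP^{\rm nr}}{(n+1)!}\Big).
\]
To estimate $\mathcal L^n$, pass from the parameters $(7\rho/8,s)$ to $(3\rho/4,s-\delta)$ in $n$ equal steps. In one step, the harmonic $k$ of $\chi$ and the harmonic $l$ of $G$ contribute to the harmonic $k+l$ of $\mathcal LG$ at most
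\[
|\hat G_l|\,|l\cdot\partial_y\hat\chi_k|+|\hat\chi_k|\,|k\cdot\partial_y\hat G_l|\le\frac{4(|l|_1+n)}{\rho^2}\sup|\hat P_k|\,\sup|\hat G_l| .
\]
Since $|l|_1e^{-\delta|l|_1/n}\le n/\delta$, the convolution inequality shows that each step multiplies the quasi-norm by at most $8n\mu/\delta$. Using $n^n\le e^nn!$ we obtain
\[
\|P'\|^q_{q;3\rho/4,s-\delta}\le2\sum_{n\ge1}(8e\mu/\delta)^{qn}\,\|P\|^q_{q;\rho,s}.
\]
This proves (a), because $q\ge1/3$.

\textbf{Step 3: the frequency map.} By Lemma \ref{lem:cauchy}, $|\av P_y|_1\le C\mu\rho$ and $\|\av P_{yy}\|\le C\mu$ on $D_{3\rho/4}(y_0)$. Hence Lemma \ref{lem:cube} applies to $K^t:=K+t\av P$ for $0\le t\le1$, and gives $Y_t$ and $J_t$. We have $\partial_tY_t=-(K^t_{yy})^{-1}\av P_y$, so $|\partial_tY_t|_1\le C\eta\mu\rho$. Also
\[
-\partial_t\log J_t=\tr\big(\av P_{yy}(K^t_{yy})^{-1}\big)+\partial_y\log\det K^t_{yy}\cdot\partial_tY_t .
\]
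Both terms are $O(\eta\mu)$, by Lemmas \ref{lem:cauchy} and \ref{lem:cube}(a). This proves (c).

\textbf{Step 4: the flux.} For $p\in\mathcal U$, write $\phi^{-t}(p)=(y(t),x(t))$ and $\omega(t):=K^t_y(y(t))$. If $p\notin\phi(\mathcal U_+)$, then $\omega(1)\notin Q$, so $\omega(t)$ meets $\partial Q$. In the coordinates $(\omega,x)$ this motion transports the measure $J_t\,d\omega\,dx$, and
\[
\dot\omega=V_t(\omega,x):=\big(\av P_y+K^t_{yy}\chi_x\big)(Y_t(\omega),x),\qquad |V_t|_1\le C\mu\rho\ \text{ on }D_h(Q)\times\T^d .
\]
By the area formula, the set of such points $p$ has measure at most $\int_0^1\int_{\T^d}\int_{\partial Q}|V_t\cdot\mathbf n|\,J_t$. Lemma \ref{lem:cube}(c) and the bound $J_t\le2J$ give (d).
\end{proof}

\subsubsection{Iteration of the KAM step}

Set $h_j:=2^{-j}R$ and $\rho_j:=32\eta h_j$, so that $\rho_0\le r/(16\eta)$. By the Schwarz lemma, $\|K_{yy}-A\|\le2\rho_0/r\le1/(8\eta)$ on $D_{\rho_0}(y_*)$. Thus Lemma \ref{lem:cube} applies to $K$ and $\Omega$. It gives $Y_0$ and $J_0$, and $U=Y_0(\Omega)$. Let $\PP$ be the probability measure on $\Omega$ proportional to $J_0\,d\omega$. It is the image under $K_y$ of the normalized Lebesgue measure of $U$.

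With a small absolute constant $c_1$, define
\[
\bar N:=\big(\rho_0^{-2}\|P\|_{q;r,\sigma}\big)^q,\qquad \nu:=c_1\sigma^2\theta^3/\eta .
\]
We may assume $P\neq0$. If $\bar N>\nu$, then $\mathfrak e\ge1$ for a suitable $C_*$, and there is nothing to prove. Otherwise, let $j_*\ge0$ be the largest integer with $2^{2qj_*}\bar N\le\nu$, and put
\[
\gamma_j:=2^{-\theta|j-j_*|/8},\qquad \delta_j:=c_2\sigma\theta\gamma_j,\qquad \nu_j:=2\nu\gamma_j^4,\qquad s_0:=\tfrac34\sigma,\qquad s_{j+1}:=s_j-2\delta_j .
\]
Since $\sum\gamma_j\le C/\theta$, we can fix the absolute constant $c_2$ so that $s_j\ge\sigma/2$ for all $j$. Then
\begin{equation}\label{small}
\sum_{j\ge0}\eta\,\nu_j\,\delta_j^{-2}\le Cc_1 .
\end{equation}
We take $c_1$ small enough for all the uses of \eqref{small} below.

A \emph{cube of generation $j$} is one of the dyadic subcubes of $\Omega$ of half-side $h_j$. We define \emph{reached} and \emph{good} cubes by induction. A reached cube $Q$ of generation $j$ carries a real point $y_j$, a symplectic map $\Phi_j$ and a decomposition
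\[
H\circ\Phi_j=K_j+P_j\quad\text{on }D_{\rho_j}(y_j)\times\T^d_{s_j},
\]
such that $\partial_yK_j(y_j)$ is the centre of $Q$. All these objects depend on $Q$. We call $Q$ good if
\[
N_j:=\mu_j^q\le\nu_j,\qquad\text{where}\quad\mu_j:=\rho_j^{-2}\|P_j\|_{q;\rho_j,s_j}.
\]
The cube $\Omega$ is reached, with $y_0=y_*$, $\Phi_0=\mathrm{id}$, $K_0=K$ and $P_0=P$. If $Q$ is good, Lemma \ref{lem:step} with $\delta=\delta_j$ gives $\phi_j$, $\Pi_j$ and $P'_j$. We then declare the $2^d$ children of $Q$ reached, with
\[
\Phi_{j+1}:=\Phi_j\circ\phi_j,\qquad K_{j+1}:=K_j+\av{P_j},\qquad P_{j+1}:=\Pi_jP_j+P'_j .
\]
The point $y_{j+1}$ is the image under $Y_+$ of the centre of the child. It lies within $\rho_j/4$ of $y_j$, so $D_{\rho_{j+1}}(y_{j+1})\subset D_{3\rho_j/4}(y_j)$.

The hypotheses of Lemma \ref{lem:step} hold on good cubes. Indeed $\mu_j\le\nu_j$, so \eqref{small} gives $\mu_j\le c\delta_j/\eta$ and
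\[
\|\partial^2_yK_j-A\|\le\frac1{8\eta}+C\sum_{i<j}\mu_i\le\frac1{4\eta}.
\]
Write $Y_j$ and $J_j$ for the objects of Lemma \ref{lem:cube} associated with $K_j$. By Lemma \ref{lem:step}(c) and \eqref{small}, $J_j\le2J_0$ on reached cubes.

We view $N_j$ as a random variable on $\Omega$, equal to $0$ on the cubes of generation $j$ that are not reached.

\begin{lemma}[Fractional moments]\label{lem:mom}
For every $j\ge0$,
\begin{equation}\label{mom}
N_j\le2\nu\,2^{2q(j-j_*)},\qquad \E N_j\le\frac{C\eta\nu}\sigma\,2^{-j_*}\,2^{-\theta(j-j_*)} .
\end{equation}
In particular, all cubes of generation $j\le j_*$ are good.
\end{lemma}

\begin{proof}
On the children of a good cube, Lemma \ref{lem:step}(a) gives $N_{j+1}\le2^{2q}N_j(1+C\nu_j/\delta_j)$. By \eqref{small}, $N_j\le2\cdot2^{2qj}\bar N$, which implies the first bound. For $j\le j_*$ that bound is at most $\nu_j$, since $2q\ge\theta/2$.

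For the second bound, note that on a reached cube of generation $j\ge1$
\begin{equation}\label{duh}
P_j=\Pi_{j-1}\cdots\Pi_0P+\sum_{i<j}\Pi_{j-1}\cdots\Pi_{i+1}P'_i .
\end{equation}
The function $P'_i$ is determined by the ancestor of generation $i$. A harmonic kept by $\Pi_{j-1}$ satisfies $k\ne0$ and $|k\cdot\omega|\le10|k|_1\rho_j$ throughout the cube. Condition on the ancestor of generation $i$. By Lemma \ref{lem:cube}(b) for $J_0$, the probability that the harmonic $k$ of $P'_i$ is present in \eqref{duh} is at most
\[
C\eta\,(1+|k|_1)\,2^{i-j}.
\]
For $i=j-1$ there is no projection, and this bound is trivially true.

Since $s_j\le s_i-2\delta_i$, the factor $1+|k|_1$ can be absorbed in the exponential weight at the cost $C/\delta_i$. Hence the conditional expectation of the contribution of $P'_i$ to $N_j$ is at most
\[
\frac{C\eta\,2^{i-j}}{\delta_i\,\rho_j^{2q}}\,\|P'_i\|^q_{q;3\rho_i/4,s_i-\delta_i}
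\le\frac{C\eta}{\delta_i^2}\,2^{-\theta(j-i)}N_i^2
\le\frac{C\eta\nu_i}{\delta_i^2}\,2^{-\theta(j-i)}N_i .
\]
Here we used that the ancestor is good. The first term of \eqref{duh} is treated in the same way, using $s_j\le3\sigma/4$. Altogether,
\[
2^{\theta j}\E N_j\le\frac{C\eta\bar N}\sigma+C\sum_{i<j}\frac{\eta\nu_i}{\delta_i^2}\,2^{\theta i}\E N_i .
\]
By \eqref{small} and induction, $2^{\theta j}\E N_j\le2C\eta\bar N/\sigma$. Finally, $\bar N2^{-\theta j_*}\le\nu2^{-j_*}$.
\end{proof}

For a reached cube $Q$ of generation $j$, set $\mathcal V(Q):=\Phi_j(Y_j(Q)\times\T^d)$.

\begin{lemma}[Convergence]\label{lem:conv}
Let $Q_0\supset Q_1\supset\cdots$ be good cubes, with $Q_j$ of generation $j$ and $\bigcap Q_j=\{\omega\}$. If $\omega$ is Diophantine, then $H$ has a regular KAM torus of frequency $\omega$ that contains $\bigcap_j\mathcal V(Q_j)$.
\end{lemma}

\begin{proof}
The norms $|\cdot|_{\rho_j}$ increase with $j$. So Lemma \ref{lem:step}(b) and \eqref{small} show that $\Phi_j$ is $2$-Lipschitz from $|\cdot|_{\rho_j}$ to $|\cdot|_{\rho_0}$. Put $\Psi_j(x):=\Phi_j(Y_j(\omega),x)$. By Lemma \ref{lem:step}(b) and (c), $|\Psi_{j+1}-\Psi_j|_{\rho_0}\le C\eta\mu_j$ on $\T^d_{\sigma/2}$. Hence $\Psi_j$ converges there to a map $\Psi=(v,\mathrm{id}+u)$ with
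\[
|u|\le C\eta\sum_j\nu_j\le10^{-3}\sigma .
\]
On $\T^d$ we have $\|u_x\|\le1/2$, so the image of $\Psi$ is a graph. It is Lagrangian, as a $C^1$ limit of Lagrangian embeddings.

Let $X_H$ be the vector field of $H$. The vector field of $K_j$ at $(Y_j(\omega),x)$ is $(0,\omega)$. Since $\Phi_j$ is symplectic, for real $x$
\[
|X_H\circ\Psi_j-(\partial_x\Psi_j)\,\omega|_{\rho_0}\le C\mu_j\rho_j/\sigma\longrightarrow0 .
\]
Thus $\Psi$ conjugates the translation by $\omega t$ to the flow of $H$.

Let $p\in\bigcap\mathcal V(Q_j)$ and $i<j$. Then $p=\Phi_i(y,x)$ for some $(y,x)\in\phi_i\circ\cdots\circ\phi_{j-1}(Y_j(Q_j)\times\T^d)$, and
\[
|y-Y_i(\omega)|\le\rho_j+C\eta\rho_i\sum_{l\ge i}\mu_l .
\]
Letting $j\to\infty$, we see that the $|\cdot|_{\rho_0}$-distance from $p$ to $\Psi_i(\T^d)$ is at most $C\eta\sum_{l\ge i}\mu_l$. Letting $i\to\infty$ gives $p\in\Psi(\T^d)$.
\end{proof}

\subsubsection{Deduction of Theorem \ref{thm:main}}

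Call a cube \emph{bad} if it is reached but not good. By Markov's inequality and Lemma \ref{lem:mom},
\begin{equation}\label{bad}
\sum_{Q\text{ bad}}\PP(Q)\le\sum_{j>j_*}\frac{\E N_j}{\nu_j}\le\frac{C\eta}{\sigma\theta}\,2^{-j_*}.
\end{equation}
On good cubes, $\mu_j=N_j^{1/q-1}N_j$. The factor $N_j^{1/q-1}$ is at most $2\nu$. For $j\le j_*$ it is at most $2\nu\,2^{(1+\theta)(j-j_*)}$, by \eqref{mom}. Using \eqref{mom} again, and $\eta\nu\le1$, we get
\begin{equation}\label{leak}
\sum_j\ \sum_{Q\text{ good of generation }j}\eta\,\mu_j\,\PP(Q)\le\frac{C\eta}{\sigma\theta}\,2^{-j_*}.
\end{equation}
By the choice of $j_*$, and since $1/(2q)\le3/2$,
\begin{equation}\label{final}
\frac\eta{\sigma\theta}\,2^{-j_*}\le\frac{2\eta}{\sigma\theta}\Big(\frac{\bar N}\nu\Big)^{1/(2q)}\le C\,\frac{\eta^2}{\sigma^4\theta^6}\,\frac{\sqrt{\|P\|_{q;r,\sigma}}}R .
\end{equation}
A frequency that lies in no bad cube lies in an infinite chain of good cubes, and almost every frequency is Diophantine. So (a) follows from \eqref{bad}, \eqref{final} and Lemma \ref{lem:conv}.

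We turn to (b). We have $\mathcal V(\Omega)=U\times\T^d$. Since $\Phi_j$ preserves volume and $J_j\le2J_0$,
\begin{equation}\label{vol}
\meas\mathcal V(Q)\le2\,\PP(Q)\meas(U\times\T^d).
\end{equation}
Remove from $U\times\T^d$ the sets $\mathcal V(Q)$ with $Q$ bad. For each good $Q$, remove also the part of $\mathcal V(Q)$ that is not covered by the sets $\mathcal V(Q')$ of its children. By Lemma \ref{lem:step}(d), this part has measure at most $C\eta\mu_j\meas\mathcal V(Q)$. By \eqref{bad}--\eqref{vol}, the total measure removed is at most $\mathfrak e\meas(U\times\T^d)$ if $C_*$ is large. Every remaining point lies in $\bigcap\mathcal V(Q_j)$ for some infinite chain of good cubes.

It remains to discard the chains with a non-Diophantine limit. Cover the non-Diophantine vectors by an open set $O$ with $\PP(O)$ arbitrarily small. Each such chain has a first cube contained in $O$, and distinct cubes obtained in this way have disjoint interiors. By \eqref{vol}, the corresponding points form a null set. Lemma \ref{lem:conv} now gives (b). \qed

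\section{Sharp measure estimate in the sup-norm}

\subsection{Assumptions}\label{ass2}

Let $\mathscr D\subset\R^d$ be any bounded set, $r>0$ and $0<s\le1$. Let $K+P$ be real-analytic on $D_r(\mathscr D)\times\T^d_s$, and assume that on this set
\[
\|K_{yy}\|\le\mathsf K,\qquad \|K_{yy}^{-1}\|\le\mathsf T,\qquad |P|\le\ve .
\]
As before, $\eta:=\mathsf{TK}$.

\subsection{Statement of the measure estimate}

\begin{theorem}\label{thm:sup}
Under the assumptions of \S\ref{ass2},
\[
\meas\big((\mathscr D\times\T^d)\setminus\mathscr K\big)\le C\,\frac{\eta^4d^{11}}{s^5}\;\Theta(s)^{3d/4}\sqrt{\frac\ve{\mathsf Kr^2}}\;\meas\big(B_{r/d}(\mathscr D)\times\T^d\big).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:sup}}

\subsubsection{Local analysis}

Define $W_k:=\prod_i\cosh(2sk_i)$, so that $\sum_kW_k^{-1/3}=\Theta(s)^d$. Choose
\begin{equation}\label{par}
t:=\frac1{d\log(e/s)},\qquad q:=\frac1{2+t},\qquad \sigma:=\frac{ts}2 .
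\end{equation}
Then $\theta\ge t/3$, and so $\sigma^{-4}\theta^{-6}\le Cd^{10}s^{-5}$.

\begin{lemma}\label{lem:norm}
If $P$ is holomorphic and $|P|\le\ve$ on $D_{2d\rho}(y_*)\times\T^d_s$, then $\|P\|_{q;\rho,\sigma}\le C\ve\,\Theta(s)^{3d/2}$.
\end{lemma}

\begin{proof}
Let $F$ be holomorphic on $\T^d_s$ with $|F|\le m$. Apply Parseval's identity on the tori $\mathrm{Im}\,x\in\{\pm s'\}^d$, average over the signs, and let $s'\uparrow s$. This gives $\sum_k|\hat F_k|^2W_k\le m^2$.

Apply this to the coefficient of $(y-y_*)^\alpha$ in the Taylor series of $P$, which is bounded by $\ve(2d\rho)^{-|\alpha|_1}$. The triangle inequality in $\ell^2$ gives
\[
\Big(\sum_kW_k\sup_{D_\rho(y_*)}|\hat P_k|^2\Big)^{1/2}\le\ve\Big(1-\frac1{2d}\Big)^{-d}\le2\ve .
\]
By H\"older's inequality, $\|P\|_{q;\rho,\sigma}\le2\ve\|b\|_{\ell^p(\Z)}^d$, where $1/p=3/2+t$ and $b(n)=e^{\sigma|n|}\cosh(2sn)^{-1/2}$. Write $b=b_0^{1-t}b_1^t$, with
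\[
b_0(n)=\cosh(2sn)^{-1/2},\qquad b_1(n)=e^{s|n|/2}b_0(n)\le\sqrt2\,e^{-s|n|/2}.
\]
H\"older's inequality again gives $\|b\|_p\le\|b_0\|_{2/3}^{1-t}\|b_1\|_{2/5}^t\le\Theta(s)^{3/2}(C/s)^{5t/2}$. By the choice of $t$, the $d$-th power of the last factor is bounded.
\end{proof}

\subsubsection{Global analysis}

Let $\rho:=r/(4d)$ and $R:=2^{-9}\mathsf K\rho/\eta^2$. Tile the frequency space with cubes of half-side $R$. Given $y\in\mathscr D$, Lemma \ref{lem:cube} provides a real $y_*$ with $|y_*-y|\le2\mathsf TR$ such that $K_y(y_*)$ is the centre of a tile containing $K_y(y)$. The cell of $y_*$ contains $y$ and lies in $B_{r/d}(\mathscr D)$.

Cells over different tiles meet in null sets. Two cells over the same tile that meet have their centres within $4\mathsf TR$ of each other, so they coincide, by the local injectivity of $K_y$. Each centre satisfies $D_{2d\rho}(y_*)\subset D_r(\mathscr D)$. Apply Theorem \ref{thm:main}(b) to each cell, with $\rho$ in place of $r$ and with the parameters \eqref{par}. Use Lemma \ref{lem:norm} and sum over the cells. \qed

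\section{Chirikov's criterion and the threshold for mechanical Hamiltonians}

\subsection{Assumptions}

In this section $H=\frac12|y|_2^2+f(x)$, and $\PP$ is the normalized Lebesgue measure on $[-1,1]^d\times\T^d$. Let $\mathscr G$ be the set of initial data whose orbit, lifted to $\R^d$, minimizes the action $\int(\frac12|\dot x|_2^2-f)\,dt$ between any two of its points. By the classical theorem of Weierstrass, $\mathscr G$ contains every invariant Lipschitz Lagrangian graph, whatever the dynamics on it. In particular $\mathscr K\subset\mathscr G$.

Theorem \ref{thm:main} applies with $\mathsf K=\eta=R=1$ and $U=[-1,1]^d$. It gives
\begin{equation}\label{mech}
\PP(\mathscr K^c)\le C\sigma^{-4}\theta^{-6}\Big(\sum_k\big(e^{\sigma|k|_1}|\hat f_k|\big)^q\Big)^{1/(2q)} .
\end{equation}

\subsection{Statement of the Theorems}

\begin{theorem}[Chirikov's criterion]\label{thm:chir}
Let $\mathcal Z_0\subset\Z^d$ consist of $M$ vectors with $0<|k|_1\le n$, no two of them opposite. Let $a_k>0$ for $k\in\mathcal Z_0$, and set
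\[
S:=\sum_{k\in\mathcal Z_0}\sqrt{a_k},\qquad L:=n\log(eM).
\]
Consider the potentials $f=\sum_{k\in\mathcal Z_0}b_k\cos(k\cdot x+\varphi_k)$ with $|b_k|\le a_k$. Each of them satisfies
\[
\PP(\mathscr K^c)\le CL^6S,
\]
and at least one of them satisfies
\[
\PP(\mathscr K^c)\ge\PP(\mathscr G^c)\ge cL^{-2}\min(1,S).
\]
\end{theorem}

For example, suppose that all $p$-tuples of $d$ rotators interact through harmonics of bounded degree and of amplitude at most $\ve$. For fixed $p$, the sum $S$ has order $d^p\sqrt\ve$, and $L$ has order $\log d$.

\begin{theorem}[The threshold]\label{thm:thr}
Fix $0<s\le1$.
\begin{itemize}
\item[(a)] If $f$ is real-analytic and $|f|\le\ve$ on $\T^d_s$, then $\PP(\mathscr K^c)\le Cd^{10}s^{-5}\,\Theta(s)^{3d/4}\sqrt\ve$.
\item[(b)] For all large $d$ there are real trigonometric polynomials $f$ with $|f|\le d^4\,\Theta(s)^{-3d/2}$ on $\T^d_s$, such that $\PP(\mathscr G)\to0$ as $d\to\infty$.
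\end{itemize}
Consequently, let $\ve_*(d,s)$ be the supremum of the $\ve$ such that $|f|\le\ve$ on $\T^d_s$ implies $\PP(\mathscr K)\ge1/2$. Then for all large $d$,
\[
\boxed{\ c\,s^{10}d^{-20}\,\Theta(s)^{-3d/2}\le\ve_*(d,s)\le d^4\,\Theta(s)^{-3d/2}\ }
\]
\end{theorem}

\subsection{A converse KAM lemma}

Let $\mathcal Z\subset\Z^d$ be a finite set of pairwise non-parallel vectors of the same Euclidean length $\kappa>0$. Put $e_k:=k/\kappa$ and $G_{kl}:=e_k\cdot e_l$. For $0<a\le1$ and signs $\epsilon_k=\pm1$, consider
\begin{equation}\label{flat}
f(x)=-a\sum_{k\in\mathcal Z}\epsilon_k\cos(k\cdot x).
\end{equation}
To an initial datum $(y,x)$ we associate
\[
\Delta_k:=e_k\cdot y/\sqrt a,\qquad w_k:=\min(1,|\Delta_k|^{-1}).
\]
Let $E_k$ be the event that $|\Delta_k|\le\frac1{10}$ and $\epsilon_k\cos(k\cdot x)\ge\cos\frac1{10}$. It says that the orbit starts near the centre of the resonance $k$.

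For $k\ne l$ we have $|k\cdot l|\le\kappa^2-1$, so $1-G_{kl}^2\ge\kappa^{-2}$. By Lemma \ref{lem:logc}, $c\sqrt a\le\PP(E_k)\le C\sqrt a$, and
\begin{equation}\label{dens}
\Delta_k\text{ has density}\le C\sqrt a,\qquad (\Delta_k,\Delta_l)\text{ has density}\le\frac{Ca}{\sqrt{1-G_{kl}^2}}\le C\kappa a .
\end{equation}
Given $B\in[1,\infty]$, put $\mathcal N:=\{l\in\mathcal Z:|\Delta_l|\le B\}$ and
\[
\Lambda:=\sum_{l\in\mathcal N}w_l,\qquad
\beta:=\sup_{x'\in\T^d}\Big|\sum_{l\notin\mathcal N}\frac{\epsilon_l\sin(l\cdot x')}{\Delta_l}\Big|,\qquad
g_k:=\beta+\sum_{l\in\mathcal N\setminus\{k\}}|G_{kl}|\,w_l .
\]

\begin{lemma}\label{lem:conj}
There is an absolute constant $c_0\in(0,1)$ with the following property. Suppose that $E_k$ holds, that $g_k\Lambda\le c_0$, and that
\begin{equation}\label{frame}
\sum_{l\in\mathcal N}w_l\,(e_l\cdot\xi)^2\le2|\xi|_2^2\qquad\text{for all }\xi\in\R^d .
\end{equation}
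Then $(y,x)\notin\mathscr G$.
\end{lemma}

\begin{proof}
Put $z=\kappa x$ and measure time in units of $1/(\kappa\sqrt a)$. The equation of motion becomes $\ddot z=-\nabla V(z)$, where $V=-\sum_l\epsilon_l\cos(e_l\cdot z)$. The initial velocity $v$ satisfies $e_l\cdot v=\Delta_l$. Write
\[
V=V_0-v\cdot\nabla\chi,\qquad V_0:=-\sum_{|\Delta_l|\le1}\epsilon_l\cos(e_l\cdot z),\qquad \chi:=\sum_{|\Delta_l|>1}\frac{\epsilon_l\sin(e_l\cdot z)}{\Delta_l}.
\]
Consider the part of $\chi$ with $l\notin\mathcal N$. By Bernstein's inequality, all its iterated derivatives along Euclidean unit vectors are bounded by $\beta$. Note that $\Lambda\ge w_k=1$, so $\beta\le1$. Hence $|\nabla V_0|_2+|\nabla\chi|_2\le2\Lambda$. By \eqref{frame}, the Hessian $\nabla^2\chi$ has Euclidean operator norm at most $3$.

The velocity increment $u:=\dot z-v$ satisfies
\begin{equation}\label{ueq}
\dot u=-\nabla V_0(z)+\frac d{dt}\nabla\chi(z)-\nabla^2\chi(z)\,u,\qquad u(0)=0 .
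\end{equation}
Gronwall's lemma gives $|u|_2\le C\Lambda$ on $[0,2\pi]$.

Let $\partial:=e_k\cdot\nabla$. Let $\psi(t)$ be $e_k\cdot z(t)$, shifted by a multiple of $\pi$ so that $\cos\psi=\epsilon_k\cos(e_k\cdot z)$ and $|\psi(0)|\le\frac1{10}$. Each of the quantities
\[
|\partial V_0-\sin\psi|,\quad|\partial^2V_0-\cos\psi|,\quad|\partial\chi|,\quad|\partial^2\chi|,\quad|\nabla\partial\chi|_2,\quad|\nabla\partial^2\chi|_2
\]
is at most $g_k$. Project \eqref{ueq} on $e_k$ and integrate. We get
\[
\dot\psi(t)=\Delta_k-\int_0^t\sin\psi+O(g_k\Lambda),\qquad 0\le t\le2\pi .
\]
So $\psi$ is within $Cg_k\Lambda$ of the pendulum solution with the same initial data, whose amplitude is less than $\frac15$. If $c_0$ is small, then $\cos\psi\ge\frac9{10}$ on $[0,2\pi]$.

Take the variation $\zeta(t)e_k$ with $\zeta(t)=\sin(t/2)$. Along the orbit,
\[
\partial^2V=\partial^2V_0-\frac d{dt}\partial^2\chi+u\cdot\nabla\partial^2\chi .
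\]
After an integration by parts, the second variation of the action is
\[
\int_0^{2\pi}\big(\dot\zeta^2-\zeta^2\,\partial^2V\big)\,dt\le\frac\pi4-\frac{9\pi}{10}+Cg_k\Lambda<0 .
\]
Thus the orbit is not minimizing.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chir}}

For the upper bound, use \eqref{mech} with $\sigma=1/n$ and $\theta=1/(3\log(eM))$. By H\"older's inequality, the last factor in \eqref{mech} is at most $CM^{\theta/(1-\theta)}S\le CS$.

For the lower bound, arrange the $a_k$ in decreasing order. Since $\sum_{m\le M}1/m\le\log(eM)$, there is an $m$ such that the first $m$ of them satisfy $\sqrt{a_k}\ge S/(m\log(eM))$. At least $m/n^2$ of these vectors have the same Euclidean length $\kappa\le n$. Let $\mathcal Z$ be such a family; its elements are pairwise non-parallel. With a small absolute constant $c_3$, put
\[
\lambda:=c_3L^{-2}\min(1,S),\qquad \sqrt a:=\lambda/\#\mathcal Z .
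\]
Then $a\le a_k$ for $k\in\mathcal Z$. Take $f$ as in \eqref{flat}, with any signs, and $B=\infty$.

For $l\ne k$, use \eqref{dens} where $|\Delta_l|\le1/\sqrt a$, and $w_l\le\sqrt a$ elsewhere. This gives $\E[w_l\,;E_k]\le Cna\log(e/\sqrt a)$. Hence
\[
\E\Big[\sum_{l\ne k}w_l\,\Big|\,E_k\Big]\le Cn\lambda\log(eM/\lambda)\le C\sqrt{c_3}.
\]
If $c_3$ is small, the event $E_k\cap\{\sum_{l\ne k}w_l\le c_0/2\}$ has probability at least $\PP(E_k)/2\ge c\sqrt a$. These events are pairwise disjoint, because $w_k=1$ on $E_k$. On each of them $\Lambda\le2$ and $g_k\le c_0/2$, so Lemma \ref{lem:conj} applies. Therefore $\PP(\mathscr G^c)\ge c\lambda$. \qed

\subsection{Proof of Theorem \ref{thm:thr}}

Part (a) follows from \eqref{mech}, \eqref{par} and Lemma \ref{lem:norm}. We prove (b), and write $\Theta=\Theta(s)$.

\textbf{Step 1: the harmonics.} The weights $\Theta^{-d}W_k^{-1/3}$ define a probability measure on $\Z^d$. Under it the coordinates are independent and identically distributed, with exponential tails. So for large $d$, at least half of the mass is carried by the vectors with $|k|\le d^{1/4}$ and $c_sd\le|k|_2^2\le C_sd$. These vectors satisfy $0\le\log W_k\le2|k|_2^2$.

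Sort them according to the two integers $|k|_2^2$ and $\lfloor\log W_k\rfloor$. One class has mass at least $c_sd^{-2}$. It is invariant under permutations and sign changes of the coordinates, and on it $W\le W_k<eW$ for some $W\ge1$. Let $\mathcal Z$ contain one vector from each pair $\pm k$ in this class, and let $M:=\#\mathcal Z$. Then
\begin{equation}\label{class}
M\ge c_sd^{-2}\Theta^dW^{1/3},\qquad \kappa^2\le C_sd,\qquad |e_k|\le C_sd^{-1/4},\qquad \frac1{M^2}\sum_{k,l}G_{kl}^2=\frac1d .
\end{equation}
The last identity holds because, by symmetry, $M^{-1}\sum_le_l\otimes e_l$ is $1/d$ times the identity matrix.

Put $\lambda:=d^{1/10}$ and $a:=(\lambda/M)^2$. Define $f$ by \eqref{flat}, with independent uniform random signs. In the remaining steps, probabilities refer jointly to the signs and to the initial datum.

\textbf{Step 2: the size of $f$.} By the maximum principle, it suffices to bound $f(\cdot+\ii s\xi)$ on $\T^d$ for $\xi\in\{\pm1\}^d$. We have $|\cos(k\cdot(x+\ii s\xi))|^2\le\cosh(2s\,k\cdot\xi)$. By the invariance under sign changes,
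\[
\sum_{k\in\mathcal Z}\cosh(2s\,k\cdot\xi)=\sum_{k\in\mathcal Z}W_k\le eWM .
\]
Apply Lemma \ref{lem:sz} for each $\xi$. With probability tending to one,
\[
\sup_{\T^d_s}|f|\le C_sa\sqrt{WMd\log d}=C_s\lambda^2\sqrt{d\log d}\,\Big(\frac{W^{1/3}}M\Big)^{3/2}\le d^4\,\Theta^{-3d/2}.
\]

\textbf{Step 3: the orbit starts in a resonance.} Let $X$ be the number of $k\in\mathcal Z$ for which $E_k$ holds. Then $\E X\ge c\lambda\to\infty$. For $k\ne l$, the angles $k\cdot x$ and $l\cdot x$ are independent and uniform. By \eqref{class} and Lemma \ref{lem:logc},
\[
\PP(E_k\cap E_l)=(1+o(1))\,\PP(E_k)\,\PP(E_l)
\]
uniformly over the pairs with $|G_{kl}|\le d^{-1/8}$. By \eqref{class}, there are at most $d^{-3/4}M^2$ other pairs $k\ne l$. By \eqref{dens}, they contribute at most $C_sd^{-1/4}\lambda^2$ to $\E X^2$. So the variance of $X$ is $o((\E X)^2)$, and $X\ge1$ with probability tending to one.

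\textbf{Step 4: the other resonances interact weakly with it.} Take $B=d^3$, and let
\[
\Gamma:=\sum_{k,l\in\mathcal N,\ k\ne l}|G_{kl}|\,w_kw_l .
\]
For $k\ne l$ we have $|G_{kl}|(1-G_{kl}^2)^{-1/2}\le2|G_{kl}|+4\kappa G_{kl}^2$. By \eqref{class}, the mean of the right side over all pairs is at most $C_sd^{-1/2}$. Hence \eqref{dens} gives
\[
\E\Lambda\le C\lambda\log d,\qquad \E\Gamma\le C_s\,d^{-1/2}\lambda^2\log^2d,\qquad \E\sum_{l\notin\mathcal N}\Delta_l^{-2}\le C\lambda d^{-3}.
\]
Apply Markov's inequality, and then Lemma \ref{lem:sz} for fixed $y$. With probability tending to one,
\[
\Lambda\le d^{1/8},\qquad \Gamma\le d^{-1/4},\qquad \beta\le d^{-1/4}.
\]
On this event, the matrix $(\sqrt{w_kw_l}\,G_{kl})_{k,l\in\mathcal N}$ has diagonal entries at most $1$, and its off-diagonal part has Hilbert--Schmidt norm at most $\sqrt\Gamma\le1$. It has the same non-zero eigenvalues as $\sum_{l\in\mathcal N}w_l\,e_l\otimes e_l$, so \eqref{frame} holds. If $E_k$ holds, then $w_k=1$, and $g_k\Lambda\le(\beta+\Gamma)\Lambda\le2d^{-1/8}$.

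By Step 3 and Lemma \ref{lem:conj}, the mean of $\PP(\mathscr G)$ over the signs tends to zero. So we can choose the signs in such a way that $\PP(\mathscr G)\to0$ and the bound of Step 2 holds. \qed

\section{Failure at the exponent $1/2$}

\subsection{Statement of the Theorem}

The exponent $q=1/2$ corresponds to Chirikov's criterion taken literally. The next result shows that Theorem \ref{thm:main}(a) fails for this exponent, whatever absolute constant is put in place of $\theta^{-6}$. The example has an indefinite twist.

\begin{theorem}\label{thm:end}
For every $S>0$ there are a dimension $d$, a quadratic form $K$ with $\mathsf K=\mathsf T=1$, and a real trigonometric polynomial $P(x)$ with the following properties. The harmonics of $P$ satisfy $|k|_1=2$, and $\sum_k|\hat P_k|^{1/2}\le3S$. The vectors $\omega\in[-1,1]^d$ for which some orbit of $K+P$ satisfies
\begin{equation}\label{lin}
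\sup_{t\in\R}|x(t)-\omega t|\le10^{-3}
\end{equation}
form a set of relative measure at most $CS$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:end}}

Take angles $x_0,\dots,x_N$ and $\tilde x_0,\dots,\tilde x_{\tilde N}$. Set $a:=(S/N)^2$, $b:=(S/\tilde N)^2$ and
\[
K:=y_0\tilde y_0+\frac12\sum_{m=1}^Ny_m^2+\frac12\sum_{j=1}^{\tilde N}\tilde y_j^2,\qquad
P:=-a\sum_{m=1}^N\cos(x_0+x_m)-b\sum_{j=1}^{\tilde N}\cos(\tilde x_0+\tilde x_j).
\]
The first group of harmonics will split each resonance of the second group into many sidebands. We let $\tilde N\to\infty$ first, and then $N\to\infty$. The set of frequencies in the statement is closed, by compactness.

Let an orbit satisfy \eqref{lin}, and let $u_m$ and $\tilde u_j$ be the components of $x(t)-\omega t$. With primes denoting time derivatives, and with $m,j\ge1$, the equations of motion are
\[
u_m''=-a\sin(x_0+x_m),\qquad \tilde u_j''=-b\sin(\tilde x_0+\tilde x_j),\qquad u_0''=\sum_j\tilde u_j'',\qquad \tilde u_0''=\sum_mu_m'' .
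\]
In particular, the bounded function $\tilde u_0-\sum_{m\ge1}u_m$ is constant.

\textbf{Step 1: the first group.} Put $\Delta_m:=\omega_0+\omega_m$ and $\alpha_m:=a/\Delta_m^2$. For $\omega$ uniform in the cube, $\E\sum_m\min(1,\alpha_m)\le2S$. So outside a set of relative measure $CS$ we may assume that $\sum_m\alpha_m$ is smaller than a given absolute constant, and that the $\Delta_m$ are rationally independent. Fix such $\omega_0,\dots,\omega_N$.

The solutions of $\phi''=-a\sin\phi$ with mean velocity $\Delta_m$ have the form
\[
\phi=\vartheta_m+\Delta_mt+F_m(\vartheta_m+\Delta_mt),
\]
where $F_m$ is odd, $2\pi$-periodic, and $F_m(\vartheta)=\alpha_m\sin\vartheta+O(\alpha_m^2)$. Hence the mean over $\T^N$ of
\[
Z_m(\vartheta):=\exp\Big(\ii\sum_lF_l(\vartheta_l)-\ii\vartheta_m\Big)
\]
is within $\alpha_m/200$ of $\alpha_m/2$. By unique ergodicity there is a $T$ such that, for all $m$ and $\vartheta$, the mean of $Z_m(\vartheta+\Delta t)$ over $0\le t\le T$ is within $\alpha_m/100$ of $\alpha_m/2$.

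\textbf{Step 2: averaging.} Put $G_{mj}(t):=\exp\big(\ii(\tilde u_0+\tilde u_j-\Delta_mt)\big)$. We claim that, for large $\tilde N$, the mean of $G_{mj}$ over any interval of length $T$ is within $\alpha_m/50$ of $\alpha_m/2$. This holds uniformly in $m$, $j$, the remaining frequencies and the orbit.

Suppose not, and take counterexamples with $\tilde N\to\infty$ on intervals $[t_n,t_n+T]$. Translate time by $t_n$ and pass to a subsequence. The functions $u_0$ and $\tilde u_j$ are bounded, and their second derivatives are at most $b\tilde N\to0$. So they converge to constants. Each $x_0+x_l$ then converges, modulo $2\pi$, to a pendulum solution as in Step 1. By \eqref{lin}, its phase $\vartheta_l$ is within $2\cdot10^{-3}$ of the limit of $\Delta_lt_n$. It follows that $\tilde u_0$ converges to $\sum_lF_l(\vartheta_l+\Delta_lt)$ plus a constant of modulus at most $10^{-3}$. Therefore
\[
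G_{mj}(t_n+t)\longrightarrow e^{\ii\gamma}Z_m(\vartheta+\Delta t),\qquad |\gamma|\le4\cdot10^{-3},
\]
uniformly on $[0,T]$. This contradicts the choice of $T$ and proves the claim.

\textbf{Step 3: the sidebands.} Let $\tilde N$ be large, and suppose that for some $m$ and $j$ the number $\varpi:=\tilde\omega_0+\tilde\omega_j+\Delta_m$ satisfies $0<\varpi\le\sqrt{b\alpha_m}$. We have $\tilde u_j''=-b\,\mathrm{Im}(e^{\ii\varpi t}G_{mj})$. Integrate this against $\sin^2(\varpi t)$ over $[0,\pi/\varpi]$. Two integrations by parts bound the left side in modulus by $2\pi10^{-3}\varpi$. By Step 2, the right side has modulus at least
\[
\frac b\varpi\Big(\frac23\alpha_m-\frac\pi{100}\alpha_m-C\varpi T\Big)\ge\frac{b\alpha_m}{2\varpi}\ge\frac\varpi2 .
\]
This is a contradiction.

So each $\tilde\omega_j$ with $j\geq1$ must avoid $N$ intervals, of lengths $\sqrt{b\alpha_m}$, with left endpoints $-\tilde\omega_0-\Delta_m$. These intervals are disjoint for large $\tilde N$. As $\tilde N\to\infty$, the upper limit of the conditional probability that all $\tilde\omega_j$ avoid them is at most $e^{-S^2\Sigma_N/2}$, where
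\[
\Sigma_N:=\frac1N\sum_{m:\ |\tilde\omega_0+\Delta_m|<1}\frac1{|\Delta_m|}.
\]
For fixed $\omega_0,\tilde\omega_0\in(-1,1)$, this is an average of independent, identically distributed, non-negative variables with infinite mean. Thus $\Sigma_N\to\infty$ almost surely. By Fatou's lemma, the relative measure in the statement is at most $CS$ when first $N$ and then $\tilde N$ are chosen large enough. \qed

\appendix
\section{Two probabilistic facts}

\begin{lemma}\label{lem:logc}
Let $y$ be uniform in $[-1,1]^d$, and let $e,e'$ be Euclidean unit vectors with $G:=e\cdot e'\ne\pm1$. The density of $e\cdot y$ is at most $C$ everywhere, and at least $c$ on $[-c,c]$. The density of $(e\cdot y,e'\cdot y)$ is at most $C(1-G^2)^{-1/2}$. Along any sequence for which $G$ and the sup-norms $|e|,|e'|$ tend to zero, these densities converge uniformly to those of independent centred Gaussians of variance $1/3$.
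\end{lemma}

\begin{proof}
These laws are log-concave, as marginals of the uniform measure on a convex body. In dimension one or two, a centred log-concave density with identity covariance is bounded above by an absolute constant, and bounded below by an absolute constant on the ball of radius $1/9$ \cite[Theorem 5.14]{LV}. A linear change of variables gives the bounds. Lindeberg's theorem gives convergence in distribution. Log-concave densities that converge in distribution to a continuous density converge uniformly \cite[Proposition 2]{CS}.
\end{proof}

\begin{lemma}[Salem--Zygmund--Kahane, see {\cite[Chapter 6]{Ka}}]\label{lem:sz}
Let $T_l$ be finitely many trigonometric polynomials on $\T^d$ with harmonics $|k|_1\le n$, and let $\epsilon_l$ be independent uniform signs. With probability at least $1-e^{-2d}$,
\[
\sup_{\T^d}\Big|\sum_l\epsilon_lT_l\Big|\le C\Big(d\log(2n)\sum_l\sup_{\T^d}|T_l|^2\Big)^{1/2}.
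\]
\end{lemma}

\begin{proof}
By Bernstein's inequality, the supremum is at most twice the maximum over a fixed grid of $(Cn)^d$ points. Apply Hoeffding's inequality at each grid point.
\end{proof}

\end{document}
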